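\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rank}_{\mathbb{R}}}

\title{Compact Clifford-Klein forms, regular subalgebras and Pontryagin classes}
\author{Claude}
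\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boche\'nski and Tralle showed that proper R-regular subalgebras of simple real Lie algebras give no standard compact Clifford-Klein forms. We remove the word ``standard'' for all regular subalgebras of real simple Lie algebras, and for all R-regular subalgebras of complex ones. The second result comes from a new obstruction: if $G/H$ is symmetric or $G$ is complex, a compact Clifford-Klein form forces the rational Pontryagin classes of the normal bundle of $K/K_H$ to vanish. This obstruction also settles the existence problem for all complex and quaternionic indefinite Grassmannians $U(p,q+q')/U(p,q)\times U(q')$ and $Sp(p,q+q')/Sp(p,q)\times Sp(q')$, and for the real ones with $q,q'\geq2$.
\end{abstract}

\section{Introduction}
\subsection{The problem}
Throughout, $G$ is a connected linear semisimple Lie group with Cartan involution $\theta$ and Cartan decomposition $\fg=\fk+\fp$, and $H$ is a closed connected $\theta$-stable subgroup.

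\begin{definition}
The space $G/H$ admits a \emph{compact Clifford-Klein form} if some discrete subgroup $\Gamma\subset G$ acts on it properly and cocompactly. The form is \emph{standard} if $\Gamma$ lies in a reductive subgroup $L$ acting properly on $G/H$.
\end{definition}

Kobayashi conjectured that a space with a compact form always has a standard one (see \cite{KY}). Standard forms are now understood. After the partial results of \cite{BT1,BT2}, Mehdi and Olbrich \cite[Proposition 2.4]{MO} proved that $G=LH$ whenever $G$ has no compact factors, so that Onishchik's classification \cite{On} applies. What remains is to exclude arbitrary discrete groups.

Following \cite{BT1}, call $\fh$ \emph{regular} if it is normalized by a maximal abelian subspace $\fa\subset\fp$, and \emph{proper regular} if also $\rk\fh<\rk\fg$. A semisimple subalgebra of a proper regular subalgebra is \emph{proper R-regular}. Such a subalgebra centralizes a non-zero vector of $\fp$. Theorem 3 of \cite{BT1} excludes these subalgebras when $\fg$ is simple. It is worded for all compact forms, but its proof concerns the standard ones. This leaves the following question.

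\begin{question}\label{q:main}
Let $\fg$ be simple and let $H$ be non-compact with $\fh$ proper R-regular. Can $G/H$ admit a compact Clifford-Klein form, standard or not?
\end{question}

The simplest instance, $SL(n,\R)/SL(m,\R)$, was open for over thirty years. It was completed by combining the work of Kassel and Tholozan \cite{KT} with that of Kassel, Morita and Tholozan \cite{KMT}. We show that the answer is negative for every regular $\fh$ and for every complex $\fg$. We do not settle Question \ref{q:main} for all non-regular subalgebras of real forms.

\subsection{Results}
Let $K=G^\theta$, $K_H=K\cap H$ and $\fp_H=\fp\cap\fh$, and let $\fq$ be the orthogonal complement of $\fp_H$ in $\fp$. We write $\fz_\fg(\fh)$ and $\fz_\fk(\fh)$ for centralizers.

\begin{theorem}\label{thm:regular}
Let $\fh$ be regular. Then $G/H$ admits a compact Clifford-Klein form if and only if $\fh$ is the direct sum of an ideal of $\fg$ and a subalgebra of $\fk$. For simple $\fg$ this means that $H$ is compact or $H=G$.
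\end{theorem}

\begin{theorem}\label{thm:centr}
Let $\fg$ be simple and $H$ non-compact. Then $G/H$ admits no compact Clifford-Klein form in either of the following cases:
\begin{enumerate}
\item $\fg$ is complex and $\fz_\fg(\fh)\neq0$;
\item $\fk$ is simple, $\fz_\fk(\fh)\neq0$, and some non-compact simple ideal of $\fh$ is not split.
\end{enumerate}
\end{theorem}

In the first case $\fh$ may be any real reductive subalgebra, so this case contains all proper R-regular subalgebras of complex simple Lie algebras. Theorem \ref{thm:centr} rests on an obstruction involving the normal bundle
$$\mathcal N=K\times_{K_H}\fq\longrightarrow K/K_H$$
of $K/K_H$ in $G/H$.

\begin{theorem}\label{thm:pont}
Assume that $G/H$ admits a compact Clifford-Klein form.
\begin{enumerate}
\item If $G/H$ is symmetric, or if $\fg$ is complex, then the rational Pontryagin classes of $\mathcal N$ vanish in all positive degrees.
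\item In general they vanish after pull-back to $K/M_H$, where $M_H$ is the centralizer in $K_H$ of a maximal abelian subspace of $\fp_H$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:grass}
Let $p,q,q'\geq1$.
\begin{enumerate}
\item $SU(p,q+q')/S(U(p,q)\times U(q'))$ admits a compact Clifford-Klein form if and only if $q=q'=1$ and $p$ is even.
\item $Sp(p,q+q')/(Sp(p,q)\times Sp(q'))$ never admits one.
\item $SO_0(p,q+q')/(SO_0(p,q)\times SO(q'))$ does not admit one if $q,q'\geq2$.
\end{enumerate}
In particular, Kobayashi's conjecture holds for all these spaces.
\end{theorem}

Our obstructions persist when $G$ is enlarged.

\begin{theorem}\label{thm:over}
Let $H\subset G'\subset G$, with $G'$ connected, semisimple and $\theta$-stable. If Theorem \ref{thm:regular}, \ref{thm:centr} or \ref{thm:pont} excludes compact forms of $G'/H$, then $G/H$ admits no compact Clifford-Klein form either.
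\end{theorem}

The proofs take place in the Riemannian symmetric space $X=G/K$. A compact form gives a subset of $X$ which meets every translate of the symmetric space of $H$ in a non-empty set of uniformly bounded diameter. For Theorem \ref{thm:regular} we take a large sphere in this subset and apply Morse theory on a flag manifold. For Theorem \ref{thm:pont} we foliate $X$ by such translates in many ways, and observe that all the leaf spaces are boundedly homotopy equivalent.

\section{Preliminaries}
\subsection{Three known theorems}

\begin{theorem}[\cite{BL}, Corollary 3]\label{thm:BL}
If $G/H$ admits a compact Clifford-Klein form, then the center of $H$ is compact.
\end{theorem}

\begin{theorem}[\cite{BS}, \cite{DKV}]\label{thm:morse}
Let $\fa\subset\fp$ be maximal abelian, with Weyl group $W$. Let $v\in\fa$ and $F=\Ad(K)v$. For every regular $x\in\fp$ the function $\langle x,\cdot\rangle$ is a Morse function on $F$ with $|Wv|$ critical points. The sum of the mod $2$ Betti numbers of $F$ is also $|Wv|$.
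\end{theorem}

Let $c:M\to\R^d$ and $c':M'\to\R^d$ be proper maps. A map $f:M\to M'$ is a \emph{bounded homotopy equivalence} if there are a map $f':M'\to M$ and homotopies $f'f\simeq\mathrm{id}$, $ff'\simeq\mathrm{id}$ with the following properties. The functions $|c'f-c|$ and $|cf'-c'|$ are bounded, and the tracks of the homotopies have uniformly bounded diameter when measured by $c$ and $c'$. The next result is the bounded form of Novikov's theorem on Pontryagin classes.

\begin{theorem}[\cite{PRW}, \cite{Ran}]\label{thm:sign}
Let $M,M'$ be oriented smooth manifolds of dimension $4i+d$ with smooth proper maps $c,c'$ to $\R^d$. If there is an orientation-preserving bounded homotopy equivalence $M\to M'$, then the regular fibers of $c$ and $c'$ have the same signature.
\end{theorem}

If $H$ has compact center, the product of its non-compact simple factors is cocompact in $H$ and has the same $\fp_H$. In view of Theorem \ref{thm:BL}, we replace $H$ by this product when proving necessary conditions. Thus, \emph{unless stated otherwise, $\fh$ is from now on semisimple without compact ideals}, so that $\fh=[\fp_H,\fp_H]+\fp_H$.

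\subsection{Transversals}
Give $X=G/K$ the metric defined by the Killing form. Symmetric subspaces carry the induced metric. Let $o$ be the base point and let $\log:X\to\fp$ be the inverse of $w\mapsto\exp(w)o$. Since $X$ has non-positive curvature, $\log$ is $1$-Lipschitz.

Put $Y=Ho=\exp(\fp_H)o$. Let $K_Y$ be the normalizer of $\fh$ in $K$. Its Lie algebra is $(\fk\cap\fh)\oplus\fz_\fk(\fh)$, and it contains the maximal compact subgroup of the original group $H$. The stabilizer of $Y$ in $G$ is $HK_Y$, so the translates of $Y$ form a manifold $\cT=G/HK_Y$.

\begin{definition}
A \emph{transversal} for $(G,H)$ is a smooth map $z:\cT\to X$ such that $z(Y')\in Y'$ for all $Y'\in\cT$, and such that the image $Z=z(\cT)$ satisfies
$$D(r):=\sup_{Y'\in\cT}\operatorname{diam}(Y'\cap Z_r)<\infty\qquad\text{for all }r\geq0.$$
Here $Z_r=\{x\in X\mid d(x,Z)\leq r\}$.
\end{definition}

\begin{proposition}\label{prop:exist}
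If $G/H$ admits a compact Clifford-Klein form, then $(G,H)$ has a transversal.
\end{proposition}
\begin{proof}
The group $\Gamma$ acts properly and cocompactly on $\cT$, because $HK_Y/H$ is compact. It is finitely generated, so by Selberg's lemma we may assume that it is torsion-free. The manifold $\{(Y',x)\mid x\in Y'\}=G/K_Y$ is a bundle over $\cT$ with contractible fiber $Y$. Its quotient by $\Gamma$ therefore has a smooth section. This gives a $\Gamma$-equivariant smooth map $z$ with $z(Y')\in Y'$. By cocompactness, $Z$ lies within bounded distance of $\Gamma o$.

The set $C_r\subset\cT$ of translates meeting the closed ball $B(o,r)$ is compact. If $Y'$ meets both $B(\gamma o,r)$ and $B(\gamma'o,r)$, then $\gamma^{-1}\gamma'C_r\cap C_r\neq\emptyset$. By properness this leaves finitely many possibilities for $\gamma^{-1}\gamma'$. Hence $d(\gamma o,\gamma'o)$ is bounded in terms of $r$, and $D$ is finite.
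\end{proof}

No group is involved in the definition of a transversal. This allows us to pass to smaller pairs.

\begin{lemma}\label{lem:hered}
Assume that $(G,H)$ has a transversal.
\begin{enumerate}
\item If $G'\supset H$ is a connected semisimple $\theta$-stable subgroup, then $(G',H)$ has a transversal.
\item If $\fg=\fg_1\oplus\fg_2$ and $\fh=\fh_1\oplus\fg_2$ with $\fh_1\subset\fg_1$, then $(G_1,H_1)$ has a transversal.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, restrict $z$ to the $G'$-translates of $Y$, which all lie in $G'o$. In the second, $X=X_1\times X_2$ and the translates of $Y$ have the form $Y_1'\times X_2$. Let $z_1(Y_1')$ be the first component of $z(Y_1'\times X_2)$. If $x\in Y_1'$ is close to the first component of $(x_1,x_2)\in Z$, then $(x,x_2)\in Y_1'\times X_2$ is equally close to $Z$. Hence the same function $D$ serves as a bound.
\end{proof}

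The next lemma is a version of one half of the Benoist--Kobayashi properness criterion \cite{Ben,Kob96}.

\begin{lemma}\label{lem:escape}
For a transversal and any $r\geq0$, the set of $x\in Z$ with $\operatorname{dist}(\log x,\Ad(K)\fp_H)\leq r$ is bounded.
\end{lemma}
\begin{proof}
Choose $k\in K$ and $y\in\fp_H$ minimizing $|\log x-\Ad(k)y|$. Differentiating in $k$ shows that $\log x$ and $\Ad(k)y$ commute. They therefore lie in a common flat, and $d(x,k\exp(y)o)\leq r$. Both $o$ and $k\exp(y)o$ lie in $kY\cap Z_{r'}$, where $r'=\max(r,d(o,Z))$. Hence $d(o,x)\leq D(r')+r$.
\end{proof}

\subsection{Rulings}
\begin{definition}
Let $S\subset K_Y$ be a closed subgroup. An \emph{$S$-ruling} is a finite-dimensional real $S$-module $V$ with a smooth map $g:V\to G$ such that $g(0)=1$, $g(sv)=sg(v)s^{-1}$ for $s\in S$, and
$$V\times Y\longrightarrow X,\qquad(v,y)\longmapsto g(v)y$$
is a diffeomorphism.
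\end{definition}

This diffeomorphism is $S$-equivariant, and its derivative at $(0,o)$ shows that $V\cong\fq$ as $S$-modules.

\begin{lemma}\label{lem:rulings}
An $S$-ruling exists in each of the following cases:
\begin{enumerate}
\item $S$ is the centralizer in $K_Y$ of a maximal abelian subspace $\fa_H\subset\fp_H$;
\item $S=K_Y$, and $\fp_H$ is the fixed space in $\fp$ of an involution of $\fg$ commuting with $\theta$;
\item $\fg$ is complex and $S$ is a maximal torus of $K_Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Choose $y_0\in\fa_H$ with the same centralizer in $\fg$ as $\fa_H$. Let $\fn$ be the sum of the positive eigenspaces of $\ad y_0$, and put $\fn_H=\fn\cap\fh$. Let $\mathfrak u$ be the orthogonal complement of $\fn_H$ in $\fn$, and $\mathfrak e$ that of $\fa_H$ in $\fz_\fp(\fa_H)$, for the inner product defined by $\theta$. These spaces are invariant under $S$ and $\ad y_0$.

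The map $\mathfrak u\times N_H\to N$, $(u,n)\mapsto\exp(u)n$, is a local diffeomorphism at the origin and commutes with the contractions defined by $\exp(-ty_0)$. Hence it is a diffeomorphism. Put $V=\mathfrak e\oplus\mathfrak u$ and $g(w,u)=\exp(w)\exp(u)$. We have $Y=N_H\exp(\fa_H)o$, and for $n\in N_H$, $a\in\fa_H$,
$$g(w,u)\,n\exp(a)o=\big(\exp(w)\exp(u)n\exp(-w)\big)\exp(w+a)o.$$
Since $\exp(w)$ normalizes $N$, the claim follows from the horospherical decomposition $X\cong N\times\fz_\fp(\fa_H)$.

2. Here $\exp(\fq)o$ is totally geodesic. Take $V=\fq$ and $g=\exp$. The map $V\times Y\to X$ is then the normal exponential map of $\exp(\fq)o$, which is a diffeomorphism (Mostow's decomposition \cite{Mos}).

3. Write $\fh=\fh_1\oplus\fh_2$, where $\fh_1$ is the ideal $\fh\cap i\fh$. Then $\hat\fh=\fh+i\fh=\fh_1\oplus\fh_2\oplus i\fh_2$ is complex semisimple and $\theta$-stable. The subalgebra $\fh$ is the fixed algebra of the involution of $\hat\fh$ which is $-1$ on $i\fh_2$, and this involution commutes with $\theta$.

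The Lie algebra of $S$ is $\mathfrak t_H\oplus\mathfrak t_Z$, where $\mathfrak t_H\subset\fk\cap\fh$ and $\mathfrak t_Z$ centralizes $\fh$, hence $\hat\fh$. Extend $\mathfrak t_H$ to a Cartan subalgebra $\hat{\mathfrak t}$ of $\fk\cap\hat\fh$. Then $S$ normalizes $\hat\fh$ and centralizes the maximal abelian subspace $i\hat{\mathfrak t}$ of $\fp\cap\hat\fh$. Case 1 gives an $S$-ruling $(V_1,g_1)$ for $(G,\hat H)$. Case 2, applied with the Killing form of $\hat\fh$, gives a ruling $(V_2,g_2)$ for $(\hat H,H)$, which is also $S$-equivariant. Take $V=V_1\oplus V_2$ and $g(v_1,v_2)=g_1(v_1)g_2(v_2)$.
\end{proof}

Let $c:X\to\fq$ be $\log$ followed by the orthogonal projection. It is a $1$-Lipschitz submersion with $c^{-1}(0)=Y$.

\begin{lemma}\label{lem:degree}
Given a transversal and a ruling, put $\sigma(v)=z(g(v)Y)$. Then $\sigma:V\to X$ and $c\sigma:V\to\fq$ are proper. The only zero of $c\sigma$ is $v=0$, and it is non-degenerate. In particular, $c\sigma$ has degree $\pm1$.
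\end{lemma}
\begin{proof}
The map $\sigma$ is a smooth section of the projection $X\cong V\times Y\to V$. It is therefore proper, and it meets the fiber $Y=c^{-1}(0)$ exactly once and transversally. By Lemma \ref{lem:escape}, $Z\cap c^{-1}(C)$ is bounded for every bounded $C\subset\fq$, so $c\sigma$ is proper.
\end{proof}

\section{Proof of Theorem \ref{thm:regular}}
The main case is that of a maximal Levi subalgebra.

\begin{proposition}\label{prop:levi}
Let $\fg$ be simple and $0\neq v\in\fp$. Assume that $\fp_H$ is the orthogonal complement of $v$ in $\fz_\fp(v)$. If $(G,H)$ has a transversal, then $\rk\fg=1$.
\end{proposition}
\begin{proof}
All cohomology in this proof has coefficients in $\mathbb Z/2$, and $b(\cdot)$ denotes its total dimension. Let $F=\Ad(K)v$, a closed connected manifold of dimension $n\geq1$. The space $T_vF=[\fk,v]$ is the orthogonal complement of $\fz_\fp(v)$ in $\fp$. Hence $\fq=\R v\oplus T_vF$ has dimension $n+1$.

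Choose a ruling by Lemma \ref{lem:rulings} and restrict $\log\circ\,\sigma$ to a large sphere in $V$. By Lemmas \ref{lem:escape} and \ref{lem:degree} we obtain a smooth map
$$x:S^n\longrightarrow\fp\setminus\Ad(K)\fp_H$$
whose projection to $\fq\setminus\{0\}$ has degree $\pm1$.

Let $Q\to F$ be the vector bundle with fibers $Q_\xi=\R\xi\oplus T_\xi F$. For $\xi=\Ad(k)v$ we have $Q_\xi=\Ad(k)\fq$, so the projection of $x(t)$ to $Q_\xi$ is never zero. Normalizing it, we get a map over $F$ into the sphere bundle,
$$J:S^n\times F\longrightarrow S(Q).$$
It has odd degree on the fiber over $v$, hence on every fiber. So $J$ itself has odd degree.

Put $f_t(\xi)=\langle x(t),\xi\rangle$. The two components of the projection of $x(t)$ to $Q_\xi$ are $f_t(\xi)\xi/|v|^2$ and the gradient of $f_t$ at $\xi$. Thus $0$ is a regular value of every $f_t$. By Ehresmann's theorem, for $\varepsilon=\pm1$ the set
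$$U^\varepsilon=\{(t,\xi)\in S^n\times F\mid\varepsilon f_t(\xi)\geq0\}$$
is a fiber bundle over $S^n$. Denote its fibers by $U^\varepsilon_t\subset F$.

\emph{Step 1: the map $H^*(F)\to H^*(U^\varepsilon)$ is injective.} Let $\omega$ be the top class of $F$. Let $\lambda\in H^n(S(Q))$ be Poincar\'e dual to the section $\xi\mapsto\varepsilon\xi/|\xi|$. Then $\lambda\cup\omega$ is the top class of $S(Q)$, so $J^*\lambda\cup\omega\neq0$ in $H^{2n}(S^n\times F)$. The image $J(U^{-\varepsilon})$ misses the section, so $J^*\lambda$ vanishes on $U^{-\varepsilon}$. If $\omega$ vanished on $U^\varepsilon$, the product would be zero, because $U^\varepsilon$ and $U^{-\varepsilon}$ cover $S^n\times F$ and meet along their common boundary. Hence $\omega$ is non-zero on $U^\varepsilon$. By Poincar\'e duality every non-zero class of $F$ divides $\omega$, and the claim follows.

\emph{Step 2: $b(U^\varepsilon_t)\geq b(F)-1$.} Since the base of the bundle is $S^n$, we have $H^j(U^\varepsilon,U^\varepsilon_t)\cong H^{j-n}(U^\varepsilon_t)$, which is zero for $j<n$. Together with Step 1, this shows that $H^j(F)\to H^j(U^\varepsilon_t)$ is injective for all $j<n$.

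\emph{Step 3.} Fix $t$ and replace $x(t)$ by a nearby regular element of $\fp$. The value $0$ stays regular, and the diffeomorphism types of $U^{\pm1}_t$ do not change. The Morse inequalities and Theorem \ref{thm:morse} give
$$|Wv|\geq b(U^{1}_t)+b(U^{-1}_t)\geq2b(F)-2=2|Wv|-2.$$
So $|Wv|\leq2$. As $W$ acts irreducibly on $\fa$, the orbit $Wv$ spans $\fa$ and has sum zero. Therefore $\dim\fa=1$.
\end{proof}

\subsection{Completion of the proof}
Suppose first that the original subalgebra $\fh$ is the sum of an ideal and a subalgebra of $\fk$. A uniform lattice in the complementary normal subgroup exists by \cite{Bor}, and it gives a compact form.

Conversely, let $G/H$ admit a compact form. The sum of the non-compact simple ideals of $\fh$ is still normalized by $\fa$. So we may keep our standing assumption on $\fh$, and we must show that $\fh$ is an ideal. By Proposition \ref{prop:exist}, $(G,H)$ has a transversal.

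For $A\in\fa$, the derivation $\ad A|_\fh$ equals $\ad A'|_\fh$ for a unique $A'\in\fh$, and $A'\in\fp_H$. For $B\in\fa$ the element $[B,A']\in\fh$ acts on $\fh$ as $[B,A]=0$ does, so it is zero. Hence $A'\in\fa$. This shows that
$$\fa=\fa_H\oplus\fa_Z,\qquad\fa_H=\fa\cap\fh,\quad[\fa_Z,\fh]=0.$$
Choose a base $\Pi$ of the restricted root system such that the roots vanishing on $\fa_Z$ are those in the span of a subset $I\subset\Pi$. For $J\subset\Pi$, let $\fg_J$ be generated by the root spaces of the roots in the span of $J$. It is semisimple of real rank $|J|$, without compact ideals, and it is simple if $J$ is connected. The subalgebra $\fg_I$ is the sum of the non-compact simple ideals of $\fz_\fg(\fa_Z)$, so $\fh\subset\fg_I$. Moreover $|I|\leq\dim\fa-\dim\fa_Z=\dim\fa_H$, so $\fh$ and $\fg_I$ have the same real rank.

We claim that $\fh=\fg_I$. By Lemma \ref{lem:hered}, $(G_I,H)$ has a transversal. The equality of ranks gives $\Ad(K\cap G_I)\fp_H=\fp\cap\fg_I$, so the image of this transversal is bounded by Lemma \ref{lem:escape}. If a unit vector $w\in\fp\cap\fg_I$ were orthogonal to $\fp_H$, the translate $\exp(tw)Y$ would be at distance $|t|$ from $o$. For large $t$ it would miss that image, which is impossible. Thus $\fp_H=\fp\cap\fg_I$, and the claim follows.

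If $\fg_I$ is not an ideal, some $\beta\in\Pi\setminus I$ is adjacent to a root of $I$. Let $J$ be the connected component of $I\cup\{\beta\}$ containing $\beta$. Then $|J|\geq2$, and
$$\fg_{I\cup\{\beta\}}=\fg_J\oplus\fg_{I\setminus J},\qquad\fh=\fg_{J\setminus\{\beta\}}\oplus\fg_{I\setminus J}.$$
By the two parts of Lemma \ref{lem:hered}, $(G_J,G_{J\setminus\{\beta\}})$ has a transversal. Take $0\neq v\in\fa\cap\fg_J$ annihilated by $J\setminus\{\beta\}$. Proposition \ref{prop:levi} applies to this vector and gives $|J|=1$, a contradiction. \hfill$\square$

\section{Proof of Theorem \ref{thm:pont}}
\begin{proposition}\label{prop:pont}
Assume that $(G,H)$ has a transversal and an $S$-ruling. Then the bundle $K\times_S\fq$ over $K/S$ has trivial rational Pontryagin classes.
\end{proposition}
\begin{proof}
Put $B=K/S$ and $E=K\times_SV\cong K\times_S\fq$. To $e=[k,v]\in E$ associate the translate $Y_e=kg(v)Y$. It is well defined because $g$ is equivariant. For each $b\in B$ the translates $Y_e$ with $e\in E_b$ partition $X$. More precisely,
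$$K\times_S(V\times Y)\longrightarrow B\times X,\qquad[k,(v,y)]\longmapsto(kS,kg(v)y)$$
is a diffeomorphism. So there is a smooth map $\pi:B\times X\to E$ over $B$ with $x\in Y_{\pi(b,x)}$. Put $\sigma(e)=z(Y_e)$. Then $\pi(b,\sigma(e))=e$ for $e\in E_b$. The points $x$ and $\sigma\pi(b,x)\in Z$ lie on one translate of $Y$, so
\begin{equation}\label{eq:key}
d(\sigma\pi(b,x),x)\leq D(r)\qquad\text{for all }b\in B,\ x\in Z_r.
\end{equation}

The map $c\sigma:E\to\fq$ is proper. Indeed, for compact $C\subset\fq$ its preimage lies in $\pi(B\times(Z\cap c^{-1}C))$, which is relatively compact by Lemma \ref{lem:escape}. By Lemma \ref{lem:degree} it has degree $\pm1$ on the fiber over the base point. Since $B$ is connected, the same holds on every fiber. Fix an orientation of $\fq$, and orient $E$ so that these degrees are $+1$.

Let $P$ be a closed connected oriented manifold of dimension $4i$. For a smooth map $\varphi:P\to B$, let
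$$M_\varphi=\{(p,e)\in P\times E\mid e\in E_{\varphi(p)}\}$$
be the total space of $\varphi^*E$, with the proper map $(p,e)\mapsto c\sigma(e)$ to $\fq$. A regular fiber $\Phi_\varphi$ of this map has trivial normal bundle and projects to $P$ with degree one. The tangent bundle of $M_\varphi$ is the pull-back of $TP\oplus\varphi^*E$. Writing $\mathcal L$ for the total Hirzebruch class, the signature theorem gives
\begin{equation}\label{eq:sign}
\operatorname{sign}\Phi_\varphi=\langle\mathcal L(TP)\cup\varphi^*\mathcal L(E),[P]\rangle.
\end{equation}

We now show that this number does not depend on $\varphi$. Given another smooth map $\varphi':P\to B$, define
$$f:M_\varphi\to M_{\varphi'},\qquad f(p,e)=\big(p,\pi(\varphi'(p),\sigma(e))\big),$$
and define $f':M_{\varphi'}\to M_\varphi$ symmetrically. Fix $(p,e)\in M_\varphi$, and put $x_0=\sigma(e)$ and $x_1=\sigma\pi(\varphi'(p),x_0)$. By \eqref{eq:key}, $d(x_0,x_1)\leq D(0)$. Hence the geodesic $(x_t)_{0\leq t\leq1}$ from $x_0$ to $x_1$ lies in $Z_{D(0)}$. The formula
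$$h_t(p,e)=\big(p,\pi(\varphi(p),x_t)\big)$$
defines a homotopy from the identity to $f'f$. By \eqref{eq:key} again,
$$d\big(\sigma\pi(\varphi(p),x_t),x_0\big)\leq D(D(0))+D(0).$$
The same estimates hold with $\varphi$ and $\varphi'$ interchanged. Since $c$ is $1$-Lipschitz, $f$ is a bounded homotopy equivalence over $\fq$. It preserves the fibers over $P$, and on each fiber it commutes up to bounded error with proper maps of degree one. So it preserves orientation, and Theorem \ref{thm:sign} gives $\operatorname{sign}\Phi_\varphi=\operatorname{sign}\Phi_{\varphi'}$.

Taking $\varphi'$ constant in \eqref{eq:sign}, we obtain
$$\langle\mathcal L(TP)\cup\varphi^*(\mathcal L(E)-1),[P]\rangle=0$$
for all $P$ and $\varphi$. Suppose that $\mathcal L(E)\neq1$, and let $\mathcal L_i(E)\in H^{4i}(B;\mathbb Q)$ be the lowest non-zero term of $\mathcal L(E)-1$. By Thom's theorem, the classes $\varphi_*[P]$ span $H_{4i}(B;\mathbb Q)$. The last identity says that $\mathcal L_i(E)$ vanishes on all of them, a contradiction. Thus $\mathcal L(E)=1$, which is equivalent to the assertion.
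\end{proof}

\subsection{Completion of the proof}
By Proposition \ref{prop:exist} there is a transversal. The bundle $\mathcal N$ is pulled back from $\mathcal N_Y=K\times_{K_Y}\fq$. If $G/H$ is symmetric, apply Proposition \ref{prop:pont} to the second ruling of Lemma \ref{lem:rulings}. If $\fg$ is complex, the third ruling shows that the classes of $\mathcal N_Y$ vanish on $K/S$, where $S$ is a maximal torus of $K_Y$. They then vanish on $K/K_Y$, because $H^*(K/K_Y;\mathbb Q)\to H^*(K/S;\mathbb Q)$ is injective. The general statement follows from the first ruling, whose group $S$ contains $M_H$. \hfill$\square$

\section{Proofs of Theorems \ref{thm:centr}, \ref{thm:grass} and \ref{thm:over}}

\noindent\textit{Proof of Theorem \ref{thm:centr}.}
Suppose that a compact form exists, so that there is a transversal. After our reduction $\fh$ is non-zero, and its centralizer has not become smaller. In the first case $\fz_\fg(\fh)$ is a non-zero complex $\theta$-stable subspace, so it meets $\fk$ non-trivially. Thus in both cases $\fk$ is simple and $\fz_\fk(\fh)\neq0$.

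There is a torus $S\subset K_Y$ which admits an $S$-ruling, and whose Lie algebra $\mathfrak s$ contains non-zero vectors
$$\zeta\in\fz_\fk(\fh),\qquad\eta\in\fk\cap\fh.$$
In the first case take a maximal torus of $K_Y$. In the second take a maximal torus of the centralizer of $\fa_H$ in $K_Y$. The Lie algebra of this centralizer is $\fz_{\fk\cap\fh}(\fa_H)\oplus\fz_\fk(\fh)$, and its first summand is non-zero because $\fh$ is not split.

The bundle $K\times_S(\fp_H\oplus\fq)=K\times_S\fp$ is trivial. Hence Proposition \ref{prop:pont} gives $p_1(K\times_S\fp_H)=0$ in $H^4(K/S;\R)$. Identify $H^4(BS;\R)$ with the quadratic forms on $\mathfrak s$. This Pontryagin class is then the image of a non-zero multiple of
$$\kappa(A)=\operatorname{tr}\big((\ad A|_{\fp_H})^2\big).$$
Since $\fk$ is simple, $H^1(K;\R)=H^2(K;\R)=0$, and $H^3(K;\R)$ is spanned by a class transgressing to the Killing form of $\fk$. By the spectral sequence of $K\to K/S\to BS$, the kernel of $H^4(BS;\R)\to H^4(K/S;\R)$ is spanned by the restriction of this form. So $\kappa$ is a multiple of a definite form on $\mathfrak s$.

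As $\kappa(\zeta)=0$, we get $\kappa=0$. The skew-symmetric operator $\ad\eta|_{\fp_H}$ therefore vanishes. Since $\fp_H$ generates $\fh$, the vector $\eta$ is central in $\fh$. This contradicts semisimplicity. \hfill$\square$

\medskip
\noindent\textit{Proof of Theorem \ref{thm:grass}.}
Here $H$ denotes the original symmetric subgroup. Let $\mathbb F$ be $\C$, $\mathbb H$ or $\R$, respectively. The space $K/K_H$ is the Grassmannian of $q'$-planes in $\mathbb F^{q+q'}$, oriented if $\mathbb F=\R$. We have $\fq=\operatorname{Hom}_{\mathbb F}(\mathbb F^p,\mathbb F^{q'})$, so $\mathcal N$ is the sum of $p$ copies of the real bundle $\mathcal S$ underlying the tautological bundle. Thus $p_1(\mathcal N)=p\cdot p_1(\mathcal S)$ rationally. We restrict this class to a smaller Grassmannian.
\begin{itemize}
\item If $\mathbb F=\C$ and $q+q'\geq3$, use the lines or the planes in $\C^3$. On this copy of $\C P^2$ we have $p_1(\mathcal S)=\pm a^2$, where $a$ generates $H^2$.
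\item If $\mathbb F=\mathbb H$, use $\mathbb HP^1=S^4$, on which $p_1(\mathcal S)$ is twice a generator.
\item If $\mathbb F=\R$ and $q,q'\geq2$, use the oriented planes in $\R^4$. This is $S^2\times S^2$, and $p_1(\mathcal S)=(a_1+a_2)^2=2a_1a_2$ for generators $a_1,a_2$ of the two factors.
\end{itemize}
In each case the class is rationally non-zero, and Theorem \ref{thm:pont} excludes a compact form.

Only $SU(p,2)/U(p,1)$ remains. For odd $p$ it has no compact form by \cite[Theorem 1.6]{KMT}. For $p=2n$ it has the standard form given by $L=Sp(n,1)$; see \cite{KY}. \hfill$\square$

\medskip
\noindent\textit{Proof of Theorem \ref{thm:over}.}
Suppose that $G/H$ admits a compact form. Then $H$ has compact center, and $(G',H)$ has a transversal by Proposition \ref{prop:exist} and Lemma \ref{lem:hered}. The necessary conditions in Theorems \ref{thm:regular}, \ref{thm:centr} and \ref{thm:pont} were derived from these two facts alone. \hfill$\square$

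\section{Comparison with known results}
The closest general result is the following.

\begin{theorem}[\cite{KMT}, Theorem 1.3]
If $G/H$ admits a compact Clifford-Klein form, then the sphere bundle of $\mathcal N$ is fiber-homotopically trivial.
\end{theorem}

Rational Pontryagin classes are not invariants of fiber homotopy type, so Theorem \ref{thm:pont} does not follow from this. For the spaces of Theorem \ref{thm:grass}, \cite[Theorem 1.6]{KMT} gives a divisibility condition on $p$, which infinitely many $p$ satisfy for each pair $(q,q')$.

Theorem \ref{thm:pont} is what Tholozan's geometric fibration conjecture \cite{Tho} predicts, since that conjecture would make $\mathcal N$ trivial. Pontryagin classes were used by Tojo \cite{Toj} as obstructions for the tangential symmetric spaces of \cite{KY}. The degree argument of Lemma \ref{lem:degree} is close in spirit to \cite{KMT}. Using the logarithm of a non-positively curved space to obtain Euclidean control is a familiar device in work on the Novikov conjecture; see \cite{FW}.

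Several families in Theorem \ref{thm:regular} were known. These include the case of equal real ranks \cite{Kob89}, the spaces $SL(p+q,\R)/(SL(p,\R)\times SL(q,\R))$ with $pq$ even \cite{Ben}, and the families in \cite[Corollary 1.16]{KT} and \cite[Theorem 1.5]{KMT} that come from Levi subgroups. Our proof treats all root systems at once, and uses neither Anosov representations nor $K$-theory. The dynamical results on centralizers \cite{Zim,LMZ,LZ,Con} require a centralizer of real rank at least two, whereas in Theorem \ref{thm:centr} a circle suffices.

Theorems \ref{thm:regular} and \ref{thm:over} also apply to many non-regular subalgebras.

\begin{corollary}
Let $\mathbb F$ be $\R$, $\C$ or $\mathbb H$, and let $m\geq2$. For every non-trivial continuous homomorphism $\rho:SL(m+1,\mathbb F)\to G$, the space $G/\rho(SL(m,\mathbb F))$ admits no compact Clifford-Klein form.
\end{corollary}
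\begin{proof}
Choose $\theta$ preserving the images of both groups, and let $G'$ be the image of $\rho$. The subalgebra $\mathfrak{sl}(m,\mathbb F)$ is regular in the simple algebra $\fg'$, and it is neither compact nor equal to $\fg'$.
\end{proof}

Question \ref{q:main} in full, for non-regular subalgebras of real forms, is not decided here. Nor do our results decide the open cases among the real Grassmannians with $\min(q,q')=1$, such as the pseudo-Riemannian hyperbolic space of signature $(4,2)$. For these, $K/K_H$ is a sphere and $\mathcal N$ is stably trivial.

\end{document}
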